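\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\p}{\partial}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Rm}{\mathrm{Rm}}

\title{Hypertranscendence of periodic Green functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Green function, flat torus, Ewald sum, hypertranscendence, instantons, Kummer surfaces}

\begin{document}

\begin{abstract}
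For every flat torus of dimension at least three, we prove that the Green function satisfies no algebraic partial differential equation apart from the consequences of the Laplace equation. The same holds for all Bloch periodic solutions of the Laplace and Helmholtz equations with poles. Thus the differential equation of the Weierstrass function has no analogue in higher dimension, and the Ewald potential has no closed formula. We deduce that two nonlinear objects have no closed formula either: very general twisted instantons on any given flat four-torus, and the Ricci-flat metric in a very general K\"ahler class on any given Kummer surface.
\end{abstract}
\maketitle

\section{Introduction}

This paper deals with the question whether the Green function of a flat torus can be written in closed form. Given a lattice $\Lambda\subset\R^m$, this is the periodic function $G$ of mean zero such that
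\[
-\Delta G=\sum_{v\in\Lambda}\delta_v-\frac{1}{\Vol(\R^m/\Lambda)}.
\]
When $m=2$, it is expressed by a theta function, see for instance \cite{LW}. Its derivative $\p_z^2G$ is, up to constants, the Weierstrass function, and so satisfies the nonlinear equation $\wp'^2=4\wp^3-g_2\wp-g_3$. When $m\geq3$, the function $G$ and its derivatives were introduced as analogues of elliptic functions by Appell \cite{Ap} and Fueter \cite{Fu}, and as potentials of crystals by Ewald \cite{Ew}. They are known through infinite series and integrals. We want to decide whether, for some lattice, they satisfy a nonlinear algebraic differential equation of their own, or admit a finite formula.

We will work in a wider setting. Fix $E\in\R$ and a character $\chi:\Lambda\to U(1)$. By a \emph{periodic solution} we mean a distribution $u$ on $\R^m$ such that
\begin{itemize}
\item $u(x+v)=\chi(v)u(x)$ for all $v\in\Lambda$,
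\item there are $c\in\C$, a finite union $\Sigma$ of $\Lambda$-orbits and polynomials $P_p$ with
\begin{equation}\label{main}
(\Delta+E)u=c+\sum_{p\in\Sigma}P_p(\p)\delta_p .
\end{equation}
\end{itemize}
Such a $u$ is real analytic on $\R^m\setminus\Sigma$. We call $p\in\Sigma$ a \emph{pole} if $P_p(\zeta)$ is not divisible by $\zeta_1^2+\dots+\zeta_m^2+E$. At the other points of $\Sigma$ the singularity is removable.

Our first theorem determines all the algebraic differential equations satisfied by $u$. It makes no assumption on the lattice.

\begin{thm}[Hypertranscendence]\label{thm1}
Let $m\geq3$ and let $u$ be a periodic solution with at least one pole. Then the derivatives
\[
\p^\alpha u,\qquad \alpha\in\mathbb{N}^m,\quad \alpha_m\leq1,
\]
are algebraically independent over $\C(x_1,\dots,x_m)$. Equivalently, every polynomial relation between $x$, $u$ and the derivatives of $u$ belongs to the ideal generated by $\Delta u+Eu-c$ and its derivatives.
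\end{thm}

To draw the consequence for closed formulas, we need a definition. For an analytic germ $f$ in any number of variables, let $t_k(f)$ be the transcendence degree over $\C$ of the field generated by the $\p^\alpha f$ with $|\alpha|\leq k$. Set
\[
\cF_r=\{f \;:\; t_k(f)=O(k^r)\text{ as }k\to\infty\}.
\]
The class $\cF_0$ consists of the differentially algebraic functions. It contains the algebraic, elementary, Bessel, hypergeometric, elliptic and Painlev\'e functions, and the theta functions of abelian varieties. The class $\cF_r$ contains moreover \emph{all} analytic functions of $r$ variables. Each class is stable under composition, differentiation, taking primitives and implicit functions, and solving ordinary differential equations (Lemma \ref{closure}).

\begin{cor}[No closed formula]\label{cor1}
Under the assumptions of Theorem \ref{thm1}, no germ of $u$ belongs to $\cF_{m-2}$. In particular, the Green function of a flat torus of dimension $m\geq3$ cannot be obtained, by finitely many of the above operations, from differentially algebraic functions and arbitrary analytic functions of $m-2$ variables.
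\end{cor}

Periodic Green functions appear as first order terms in gluing constructions, and this allows us to pass to nonlinear equations. Below, \emph{very general} means outside a countable union of proper closed real analytic subsets.

We begin with instantons. On $S^4$ they are all rational \cite{ADHM}, and one may look for a similar description on a torus $T=\R^4/\Lambda$, see \cite{tH,BvB}. Let $a,b:\Lambda\to\{\pm1\}$ be distinct nontrivial characters, and let $V_0=L_a\oplus L_b\oplus L_{ab}$ be the associated flat $SO(3)$-bundle. For $q\geq1$, let $V_q$ be the $SO(3)$-bundle with $w_2(V_q)=w_2(V_0)$ and $p_1(V_q)=-4q$. We consider the moduli space of anti-self-dual (ASD) connections on $V_q$ with finite stabiliser. We denote by $\mathcal{M}_q$ any connected component which contains the connections obtained by gluing $q$ small instantons to $V_0$ at distinct points, see Section \ref{gluing}.

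\begin{thm}[Instantons on a torus]\label{thm2}
Let $T$ be any flat four-torus and $q\geq1$. For a very general $A\in\mathcal{M}_q$, there is no local gauge in which the coefficients of $A$ belong to $\cF_2$.
\end{thm}

Our last result concerns Ricci-flat K\"ahler metrics. Let $(T,\omega_0)$ be a flat complex torus of dimension $n\geq2$. Let $H$ be a finite group of holomorphic isometries with linear parts in $SU(n)$, such that the set $S$ of points with nontrivial stabiliser is finite and nonempty. We say that $X$ is \emph{of Kummer type} if there is a crepant resolution $\pi:X\to T/H$, and an effective exceptional divisor $\mathcal{E}$ with $-\mathcal{E}$ relatively ample. Examples are all Kummer surfaces, among them the Fermat quartic, and the rigid threefold which resolves the $27$ singular points of $(\C/\Z[e^{2\pi i/3}])^3/\Z_3$.

\begin{thm}[Ricci-flat metrics of Kummer type]\label{thm3}
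Let $X$ be any manifold of Kummer type, and let $g$ be the Ricci-flat metric in a very general K\"ahler class on $X$.
\begin{enumerate}
\item[(i)] If a polynomial relation between the components of $\Rm,\nabla\Rm,\dots$ holds in all unitary frames over a nonempty open subset of $X$, then it holds on every Ricci-flat K\"ahler manifold of dimension $n$.
\item[(ii)] There are no real local coordinates in which the coefficients of $g$ belong to $\cF_{2n-2}$.
\end{enumerate}
\end{thm}

\begin{rem}
In Theorems \ref{thm2} and \ref{thm3} the torus is arbitrary, but the connection or the K\"ahler class is very general. We do not prove that the exceptional sets are empty.
\end{rem}

Let us place these results with respect to earlier work. There is a large literature on rapidly convergent representations of periodic Green functions, see \cite{Li,Mo,Ty} and the references there. To our knowledge, it was not known whether these functions admit a closed formula or an extra differential equation, even for the cubic lattice in $\R^3$.

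Theorem \ref{thm1} belongs to the line of H\"older's theorem on the Gamma function \cite{Ho}. The closest result we know is due to Ostrowski \cite{Os}: the exponents of a differentially algebraic Dirichlet series span a finite dimensional $\Q$-vector space. The counting of derivatives behind the classes $\cF_r$ also goes back to \cite{Os} and to Hilbert. The use of Kronecker's theorem to move the phases of a Dirichlet series independently is Bohr's idea, and Voronin \cite{Vo} deduced differential independence of zeta functions from density statements of this kind. These results concern one variable. In our situation one must separate partial derivatives, while arbitrarily many Fourier modes may share one exponent. We handle this by a sieve and a mean square estimate.

Kachru--Tripathy--Zimet \cite{KTZ} and Fu--Xiao--Yau \cite{FXY} have given explicit descriptions of K3 metrics. These involve infinite sums, in \cite{FXY} the Green kernel of $\R^4/\Z^4$, so there is no conflict with Theorem \ref{thm3}.

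The paper is organised as follows. In Section \ref{S2} we expand $u$ in Fourier series above a layer of poles, which gives a Dirichlet series in the height, and we estimate its coefficients. In Section \ref{S3} we sort the exponents into classes, and show that the classes are independent and of density zero. Theorem \ref{thm1} and Corollary \ref{cor1} are proved in Section \ref{S4}, the key estimate being Proposition \ref{key}. Sections \ref{S5} and \ref{S6} contain the proofs of Theorems \ref{thm2} and \ref{thm3}. In Section \ref{S7} we discuss other operators and the role of the assumptions.

\tableofcontents

\section{Fourier expansion above a layer of poles}\label{S2}

Throughout Sections \ref{S2} to \ref{S4}, $u$ is as in Theorem \ref{thm1}. Modulo the ideal of that theorem, every differential polynomial is congruent to a polynomial in $x$ and the $\p^\alpha u$ with $\alpha_m\leq1$. This polynomial is unique, because Cauchy data can be prescribed freely. So the two forms of the theorem are indeed equivalent. The second form is invariant under Euclidean motions, and we may choose convenient coordinates.

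If $\chi$ is nontrivial then $c=0$. If $\chi$ is trivial and $E\neq0$, we subtract $c/E$ from $u$. Thus we assume that $c=0$ unless $E=0$.

\subsection{The expansion}
Choose coordinates $x=(y,t)\in\R^{m-1}\times\R$ such that $\Lambda'=\Lambda\cap\{t=0\}$ has rank $m-1$ and some pole lies in $\{t=0\}$. The heights $t(\Sigma)$ form a discrete set. Fix $h>0$ such that $0$ is the only height in $[-h,h]$. Let $(y_p,0)$, $p\in\Sigma_0$, be representatives of $\Sigma\cap\{t=0\}$ modulo $\Lambda'$.

Write $\chi(v)=e^{i\theta\cdot v}$ for $v\in\Lambda'$, and set
\begin{gather*}
\Gamma_0=\{j\in\R^{m-1}: j\cdot\Lambda'\subset2\pi\Z\},\qquad
\Gamma=\{\kappa\in\theta+\Gamma_0:|\kappa|^2>E\},\\
\mu_\kappa=\sqrt{|\kappa|^2-E},\qquad \Gamma(R)=\{\kappa\in\Gamma:R\leq|\kappa|\leq2R\}.
\end{gather*}
We expand $u=\sum_{\kappa\in\theta+\Gamma_0}u_\kappa(t)e^{i\kappa\cdot y}$. Only finitely many $\kappa$ lie outside $\Gamma$. Solving the ordinary differential equation for $u_\kappa$, we get $u=u^0+v$ on $0<t\leq h$, where
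\begin{equation}\label{v}
v(y,t)=\sum_{\kappa\in\Gamma}\left(a_\kappa e^{-\mu_\kappa t}+b_\kappa e^{\mu_\kappa t}\right)e^{i\kappa\cdot y},
\end{equation}
and $u^0$ is a finite linear combination of functions $e^{i\kappa\cdot y}t^je^{i\beta t}$ with $\beta\in\R$ and $0\leq j\leq2$.

\begin{lem}\label{coeff}
Let $|\Lambda'|$ be the covolume of $\Lambda'$. Then $b_\kappa=O(e^{-\mu_\kappa h})$ and
\[
a_\kappa=-\frac{1}{2\mu_\kappa|\Lambda'|}\sum_{p\in\Sigma_0}e^{-i\kappa\cdot y_p}P_p(i\kappa,-\mu_\kappa)+O(e^{-\mu_\kappa h}).
\]
\end{lem}
\begin{proof}
Write $\mu=\mu_\kappa$. By \eqref{main}, near $[-h,h]$ we have
\[
u_\kappa''-\mu^2u_\kappa=\frac1{|\Lambda'|}\sum_{p\in\Sigma_0}e^{-i\kappa\cdot y_p}P_p(i\kappa,\p_t)\delta_0 .
\]
For $-h\leq t<0$ write $u_\kappa=a'_\kappa e^{-\mu t}+b'_\kappa e^{\mu t}$. Since $-e^{-\mu|t|}/2\mu$ is a fundamental solution, $a_\kappa-a_\kappa'$ is the main term in the statement. Moreover,
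\[
2a'_\kappa e^{\mu h}=\left(u_\kappa-\mu^{-1}\p_tu_\kappa\right)(-h),\qquad
2b_\kappa e^{\mu h}=\left(u_\kappa+\mu^{-1}\p_tu_\kappa\right)(h).
\]
Both are bounded in $\kappa$, because $u$ is smooth near $t=\pm h$.
\end{proof}

In particular, the series \eqref{v} and all its derivatives converge absolutely and uniformly when $y\in\R^{m-1}$ and $t$ is \emph{complex}, with $\mathrm{Re}\,t$ in a compact subset of $(0,h)$.

\subsection{Size of the coefficients}
We call \emph{symbol} a function
\[
f(\kappa)=A(\kappa)+B(\kappa)\sqrt{|\kappa|^2-E},
\]
where $A,B$ are polynomials and $\kappa\in\R^{m-1}$ is large. As $m-1\geq2$, the polynomial $|\kappa|^2-E$ is not a square in $\C(\kappa)$. Hence $f\equiv0$ only if $A=B=0$. Expanding the square root gives a convergent expansion
\[
f(r\vartheta)=\sum_{j\leq j_0}r^jf_j(\vartheta),\qquad \vartheta\in S^{m-2},\quad r\gg1,
\]
in which each $f_j$ is a polynomial function on the sphere. For $f\not\equiv0$, the largest $j$ with $f_j\not\equiv0$ is the \emph{order} of $f$. The sphere is connected, so this $f_j$ vanishes only on a null set.

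\begin{lem}\label{size}
There is $d\in\Z$ with the following properties. First, $a_\kappa=O(|\kappa|^d)$ as $\kappa\to\infty$. Second, for every continuous function $I\geq0$ on $S^{m-2}$, not identically zero,
\[
\lim_{R\to\infty}R^{-2d-m+1}\sum_{\kappa\in\Gamma(R)}|a_\kappa|^2\,I(\kappa/|\kappa|)>0 .
\]
\end{lem}
\begin{proof}
Divide $P_p$ by $\zeta_1^2+\dots+\zeta_m^2+E$ with respect to $\zeta_m$. This shows that $P_p(i\kappa,-\mu_\kappa)$ is a symbol, which is nonzero exactly when $p$ is a pole. Let $d+1$ be the largest order of these symbols for $p\in\Sigma_0$. By Lemma \ref{coeff},
\[
a_\kappa=|\kappa|^d\sum_{p\in\Sigma_0}e^{-i\kappa\cdot y_p}\sigma_p(\kappa/|\kappa|)+O(|\kappa|^{d-1}),
\]
where the $\sigma_p$ are polynomial functions on the sphere, not all zero.

Expand the square. For $p\neq p'$, choose $j\in\Gamma_0$ with $e^{-ij\cdot(y_p-y_{p'})}\neq1$. Replacing $\kappa$ by $\kappa+j$ in the normalised sum of the $(p,p')$ terms shows that this sum equals its own multiple by $e^{-ij\cdot(y_p-y_{p'})}$, up to $o(1)$. So it tends to zero. The terms with $p=p'$ are Riemann sums. Their total converges to a positive multiple of
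\[
\sum_{p\in\Sigma_0}\int_{1\leq|\xi|\leq2}|\xi|^{2d}\,\big(|\sigma_p|^2I\big)(\xi/|\xi|)\,d\xi>0 .\qedhere
\]
\end{proof}

\section{Arithmetic of the exponents}\label{S3}

\subsection{Square classes}
Fix a basis $e_1,\dots,e_{m-1}$ of $\Gamma_0$, and consider the polynomial
\[
Q(\xi)=\Big|\theta+\sum_{i}\xi_ie_i\Big|^2-E .
\]
Its quadratic part is nondegenerate. Let $\K\subset\R$ be the field generated by its coefficients, so that $\mu_\kappa^2\in\K^*$ for all $\kappa\in\Gamma$.

\begin{defn}
Two elements $\kappa,\kappa'\in\Gamma$ are in the same \emph{class} if $\mu_\kappa/\mu_{\kappa'}\in\K$.
\end{defn}

Note that elements of equal length are in the same class.

\begin{lem}\label{indep}
If $\kappa_1,\dots,\kappa_r$ lie in distinct classes, then $\mu_{\kappa_1},\dots,\mu_{\kappa_r}$ are linearly independent over $\K$.
\end{lem}
\begin{proof}
These numbers generate a Galois extension of $\K$, and the Galois group acts on each of them by a character with values $\pm1$. The characters are distinct, since no quotient $\mu_{\kappa_i}/\mu_{\kappa_j}$ with $i\neq j$ lies in $\K$.
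\end{proof}

The next lemma is an instance of the sieve for thin sets, compare \cite[Chapter 3]{Se}. We include the proof because $\K$ may be transcendental.

\begin{lem}\label{thin}
Each class $C$ satisfies $\#(C\cap\Gamma(R))=o(R^{m-1})$.
\end{lem}
\begin{proof}
Let $\nu=\mu_\kappa^2$ for some $\kappa\in C$. We must show that the set of $\xi\in\Z^{m-1}$ for which $Q(\xi)/\nu$ is a square in $\K$ has density zero.

Consider the ring generated by the coefficients of $Q$ and by the inverses of $2$, $\nu$, $|e_1|^2$ and $\det(e_i\cdot e_j)$. Its integral closure $\mathcal{O}$ in $\K$ is again a finitely generated ring. By the Nullstellensatz applied to $\mathcal{O}\otimes\Q$, there is a homomorphism from $\mathcal{O}$ to a number field. Infinitely many primes split completely in that field. So there is a homomorphism $\mathcal{O}\to\mathbb{F}_\ell$ for infinitely many primes $\ell$. For each of them let $\bar Q$ be the image of $Q/\nu$. If $Q(\xi)/\nu$ is a square in $\K$, then it is a square in $\mathcal{O}$, and $\bar Q(\xi)$ is a square in $\mathbb{F}_\ell$.

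The polynomial $\bar Q$ has degree two in $\xi_1$. By nondegeneracy, its discriminant is a nonzero polynomial of degree two in $\xi_2,\dots,\xi_{m-1}$. This discriminant vanishes on a proportion at most $2/\ell$ of the points. Where it does not vanish, the Legendre symbols of $\bar Q$ sum to $\pm1$ over $\xi_1\in\mathbb{F}_\ell$, so at most $(\ell+3)/2$ values of $\xi_1$ give a square. Hence, for large $\ell$, our set meets at most two thirds of the residue classes modulo $\ell$. Using $j$ such primes and the Chinese remainder theorem, its upper density is at most $(2/3)^j$, for every $j$.
\end{proof}

\subsection{Independent phases}
Fix $k\geq1$ and $t_0\in(0,h)$. For a function $f(y,t)$ we write
\[
Jf=\big(\p_y^\gamma\p_t^\epsilon f\big)_{\epsilon\in\{0,1\},\ |\gamma|+\epsilon\leq k}\in\C^N .
\]
Let $v_C$ be the part of the sum \eqref{v} indexed by the class $C$. Given real numbers $s=(s_C)$, all but finitely many of them zero, we set
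\[
v_s(y,t)=\sum_Cv_C(y,t+is_C).
\]

\begin{lem}\label{kron}
For every such $s$ there is a sequence $\sigma_l\to+\infty$ such that $Jv(y,t_0+i\sigma_l)\to Jv_s(y,t_0)$ for all $y$.
\end{lem}
\begin{proof}
For $\kappa\in C$ put $z_\kappa=e^{is_C\mu_\kappa}$. Suppose that $\sum n_\kappa\mu_\kappa=0$ is a finite relation with integer coefficients. By Lemma \ref{indep} the sum over each class vanishes, and so $\prod z_\kappa^{n_\kappa}=1$. Kronecker's approximation theorem says that, under this condition, any finite number of the $z_\kappa$ can be approximated simultaneously by $e^{i\sigma\mu_\kappa}$ with $\sigma$ arbitrarily large. A diagonal argument gives $\sigma_l\to+\infty$ with $e^{i\sigma_l\mu_\kappa}\to z_\kappa$ for all $\kappa$. We conclude by dominated convergence in \eqref{v} and its derivatives.
\end{proof}

\section{Algebraic independence of the derivatives}\label{S4}

\subsection{A mean square estimate}
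We first show that no linear differential operator can annihilate almost all the spherical pieces of \eqref{v}, except for the trivial reason.

\begin{prop}\label{key}
Let $B\subset\R^{m-1}$ be a ball and let $\lambda_{\gamma,\epsilon}$ be smooth functions on $B$. Put
\[
f(y,\kappa)=\sum_{\epsilon\in\{0,1\},\ |\gamma|+\epsilon\leq k}\lambda_{\gamma,\epsilon}(y)\,(i\kappa)^\gamma(-\mu_\kappa)^\epsilon .
\]
Let $\Gamma'$ be the complement in $\Gamma$ of finitely many classes. Assume that
\begin{equation}\label{spheres}
\sum_{\kappa\in\Gamma',\ \mu_\kappa=\mu}a_\kappa f(y,\kappa)e^{i\kappa\cdot y}=0
\end{equation}
for all $\mu>0$ and all $y\in B$. Then all the $\lambda_{\gamma,\epsilon}$ vanish identically.
\end{prop}
\begin{proof}
Suppose not, and let $e$ be the largest order of the nonzero symbols $f(y,\cdot)$, $y\in B$. The terms of order greater than $e$ vanish identically in $y$. Hence, locally uniformly in $y$,
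\[
f(y,\kappa)=|\kappa|^e\tau(y,\kappa/|\kappa|)+O(|\kappa|^{e-1}),\qquad \tau\not\equiv0,
\]
and every $y$-derivative of $f$ is $O(|\kappa|^e)$. Choose $\rho\in C_c^\infty(B)$, $\rho\geq0$, such that $I(\vartheta)=\int\rho(y)|\tau(y,\vartheta)|^2dy$ is not identically zero.

We integrate the squared modulus of \eqref{spheres} against $\rho$, and sum over the spheres in $\Gamma'(R)=\Gamma'\cap\Gamma(R)$. This gives
\begin{equation}\label{square}
\sum_{\substack{\kappa,\kappa'\in\Gamma'(R)\\|\kappa|=|\kappa'|}}a_\kappa\overline{a_{\kappa'}}\int\rho(y)f(y,\kappa)\overline{f(y,\kappa')}\,e^{i(\kappa-\kappa')\cdot y}\,dy=0 .
\end{equation}
Set $M=2d+2e+m-1$. The terms with $\kappa=\kappa'$ add up to
\[
\sum_{\kappa\in\Gamma'(R)}|a_\kappa|^2|\kappa|^{2e}\Big(I(\kappa/|\kappa|)+O(R^{-1})\Big).
\]
By Lemma \ref{thin} and the bound $a_\kappa=O(R^d)$, replacing $\Gamma'(R)$ by $\Gamma(R)$ changes this by $o(R^M)$. By Lemma \ref{size}, it is therefore at least $c_1R^M$ for large $R$, with $c_1>0$.

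Now fix $j=\kappa-\kappa'\in\Gamma_0\setminus\{0\}$. The condition $|\kappa|=|\kappa'|$ reads $2\kappa\cdot j=|j|^2$. It determines one lattice coordinate of $\kappa$ in terms of the others. So it has $O(R^{m-2})$ solutions in $\Gamma(R)$, uniformly in $j$. After $m$ integrations by parts, the corresponding integrals are $O(R^{2e}|j|^{-m})$. Since $\sum_{j\neq0}|j|^{-m}$ converges, the terms with $\kappa\neq\kappa'$ contribute $O(R^{M-1})$. This contradicts \eqref{square}.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
\begin{proof}[Proof of Theorem \ref{thm1}]
Suppose that $F(y,t,Ju)=0$ on some open set, for some $k$ and some nonzero polynomial $F(y,t,z)$. The set $\R^m\setminus\Sigma$ is connected. By analytic continuation, the identity holds for all $y\in\R^{m-1}$ and all complex $t$ with $0<\mathrm{Re}\,t<h$.

\textbf{Step 1: Removing the low modes.}
From the form of $u^0$ we get a finite expansion
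\[
F\big(y,t,Ju^0(y,t)+z\big)=\sum_{\beta\in\R,\ j\in\mathbb{N}}t^je^{i\beta t}F_{\beta,j}(y,z).
\]
The $F_{\beta,j}$ are polynomials in $z$ with coefficients real analytic in $y$, and they are not all zero. Among the nonzero ones take the smallest $\beta$, then the largest $j$, and call the result $\Phi(y,z)$. The set $Y$ of those $y$ with $\Phi(y,\cdot)\neq0$ is open and nonempty.

On the line $t=t_0+i\sigma$ we have $|t^je^{i\beta t}|\sim\sigma^je^{-\beta\sigma}$ as $\sigma\to+\infty$, while $Jv$ stays bounded. Dividing the relation by the dominant factor, we see that $\Phi(y,Jv(y,t_0+i\sigma))\to0$. Lemma \ref{kron} now gives
\begin{equation}\label{twisted}
\Phi\big(y,Jv_s(y,t_0)\big)=0\qquad\text{for all $y$ and all $s$.}
\end{equation}

\textbf{Step 2: Linearisation.}
Put $w_C(y,\sigma)=J\p_tv_C(y,t_0+i\sigma)\in\C^N$. Let $r$ be the largest integer for which there are $y_0\in Y$, distinct classes $C_1,\dots,C_r$ and reals $\sigma_1,\dots,\sigma_r$ such that the vectors $w_{C_l}(y_0,\sigma_l)$ are linearly independent. Fix such data.

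We claim that $r<N$. If $r=N$, let $s$ be supported on $C_1,\dots,C_N$. The map $s\mapsto Jv_s(y_0,t_0)$ is holomorphic on a neighbourhood of $\R^N$ in $\C^N$, and its differential at $(\sigma_1,\dots,\sigma_N)$ is invertible. The identity \eqref{twisted} extends to this neighbourhood. So $\Phi(y_0,\cdot)$ vanishes on an open subset of $\C^N$, which is impossible as $y_0\in Y$.

On a small ball $B\subset Y$ around $y_0$, the vectors $w_{C_l}(y,\sigma_l)$ remain independent. As $r<N$, there is a smooth nowhere vanishing map $\lambda:B\to(\C^N)^*$ which annihilates them. For any other class $C$, the maximality of $r$ shows that $w_C(y,\sigma)$ lies in their span. Hence
\begin{equation}\label{linear}
\lambda(y)\cdot w_C(y,\sigma)=0\qquad\text{for }y\in B,\ \sigma\in\R,\ C\notin\{C_1,\dots,C_r\}.
\end{equation}

\textbf{Step 3: Separating the exponents.}
The covector $\lambda(y)$ does not depend on $\sigma$. So the left side of \eqref{linear} is an absolutely convergent trigonometric series in $\sigma$, with frequencies $\pm\mu_\kappa$. We multiply it by $e^{i\mu\sigma}$, where $\mu>0$, and take the mean over $\sigma\in\R$. After dividing by $-\mu e^{-\mu t_0}$, we obtain \eqref{spheres}. Here the $\lambda_{\gamma,\epsilon}$ are the components of $\lambda$, and $\Gamma'$ is the complement of $C_1,\dots,C_r$. Proposition \ref{key} gives $\lambda\equiv0$, a contradiction.
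\end{proof}

\subsection{Finite formulas}
We regard real analytic germs as holomorphic germs. A map is said to be in $\cF_r$ if its components are.

\begin{lem}\label{closure}
The class $\cF_r$ contains the rational functions and all germs in at most $r$ variables. It is stable under differentiation and composition. If a map $g$ solves a system $\p_ig=f_i(x,g)$, with one equation for each variable and all $f_i\in\cF_r$, then $g\in\cF_r$. In particular, $\cF_r$ is stable under field operations, primitives of closed $1$-forms and implicit functions.
\end{lem}
\begin{proof}
A germ in $r$ variables has $O(k^r)$ derivatives of order at most $k$. The assertions on rational functions and on differentiation are clear.

The derivatives of $f\circ g$ of order at most $k$ are polynomials in those of $g$ and in the $(\p^\alpha f)\circ g$ with $|\alpha|\leq k$. The latter generate a domain which is a quotient of $\C[\p^\alpha f:|\alpha|\leq k]$. Its transcendence degree is thus at most $t_k(f)$, and $t_k(f\circ g)\leq t_k(f)+\sum_lt_k(g_l)$.

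If $\p_ig=f_i(x,g)$, the derivatives of $g$ of orders $1$ to $k$ are polynomials in the $(\p^\alpha f_i)(x,g)$ with $|\alpha|<k$, and the same argument applies. Primitives and implicit functions solve systems of this form.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Theorem \ref{thm1} gives $t_k(u)\geq\binom{k+m-1}{m-1}$, which is not $O(k^{m-2})$. The second assertion follows from Lemma \ref{closure}.
\end{proof}

\section{Instantons on flat four-tori}\label{S5}

\subsection{Zariski density in analytic families}
We say that a subset $Z$ of a real vector space $W$ is \emph{$D$-free} if no nonzero polynomial of degree at most $D$ vanishes on it. The following lemma will serve for both nonlinear applications.

\begin{lem}\label{family}
Let $\mathcal{B}$ be a connected real analytic manifold or orbifold, and let $Z_b\subset W$ for $b\in\mathcal{B}$. Assume that, locally on $\mathcal{B}$, $Z_b$ is the image of a map $\Psi_b:P\to W$, where $P$ is a fixed set and $\Psi_b(\xi)$ is real analytic in $b$ for each $\xi\in P$. Assume also that there are $b_l\in\mathcal{B}$, $\delta_l>0$ and a Zariski dense set $Z\subset W$, each point of which is a limit of points of $\delta_l^{-1}Z_{b_l}$. Then $Z_b$ is Zariski dense for very general $b$.
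\end{lem}
\begin{proof}
Let $M_1,\dots,M_L$ be the monomials of degree at most $D$. A set is $D$-free if and only if it contains points $z_1,\dots,z_L$ with $\det(M_i(z_j))\neq0$. Hence $\delta_l^{-1}Z_{b_l}$ is $D$-free for large $l$, and so is $Z_{b_l}$. The set of $b$ for which $Z_b$ is not $D$-free is locally the common zero set of the analytic functions $\det(M_i(\Psi_b(\xi_j)))$. It is therefore a proper closed real analytic subset. We take the union over $D$.
\end{proof}

\subsection{Small instantons}\label{gluing}
Let $A_0$ be the flat connection on $V_0$. We identify an $SO(3)$-bundle with its adjoint bundle. The characters $a$, $b$, $ab$ are nontrivial, so the deformation complex of $A_0$ is acyclic.

We use Taubes' gluing theorem in the following form, see \cite{Ta} and \cite[Sections 7.2 and 8.2]{DK}. Given distinct points $p_1,\dots,p_q\in T$, there is a continuous path $A_\varepsilon$, $0<\varepsilon<\varepsilon_0$, of ASD connections on $V_q$ such that, as $\varepsilon\to0$ and up to gauge,
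\begin{itemize}
\item $A_\varepsilon\to A_0$ smoothly on compact subsets of $T\setminus\{p_1,\dots,p_q\}$;
\item for each $j$ there are centres $x_{j,\varepsilon}\to p_j$ and scales $\rho_{j,\varepsilon}\to0$, such that the dilated connections converge smoothly on compact subsets of $\R^4$ to the standard instanton of charge one.
\end{itemize}
For small $\varepsilon$ the stabiliser of $A_\varepsilon$ is finite. By definition, $\mathcal{M}_q$ is the component which contains the end of such a path.

Let $A$ be any ASD connection on $T$ with finite stabiliser. The metric is flat, so $d_A^+(d_A^+)^*$ is a positive multiple of $\nabla_A^*\nabla_A$ and $\Lambda^+$ has a parallel trivialisation. It follows that $d_A^+$ is onto. The ASD equation in Coulomb gauge is quadratic. By the analytic implicit function theorem, $\mathcal{M}_q$ is a real analytic orbifold, in whose charts the connection depends analytically on the parameter in each H\"older norm.

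\subsection{The first order term}
For a connection on an annulus in $\R^4$ we put
\[
e(r)=\int_{r/2<|x|<r}|F|^2 .
\]
We need a three annulus lemma in the manner of Simon \cite{Si}.

\begin{lem}\label{annuli}
There is $\eta>0$ with the following property. If an ASD connection on $\{r/8<|x|<r\}$ has energy less than $\eta$ and $e(r/2)>32\,e(r)$, then $e(r/4)>32\,e(r/2)$.
\end{lem}
\begin{proof}
By scaling, take $r=1$. Consider a sequence of counterexamples with energy tending to zero. By Uhlenbeck's compactness theorem \cite[Section 4.4]{DK}, they converge, up to gauge and smoothly on compact subsets, to the trivial connection. The forms $F/\sqrt{e(1/2)}$ are bounded in $L^2$, anti-self-dual and $d_A$-closed. By elliptic estimates, a subsequence converges on compact subsets to a closed ASD form. For this limit,
\[
e(1/2)=1,\qquad e(1)\leq1/32,\qquad e(1/4)\leq32 .
\]
Expand the limit in eigenforms of $*d$ on the coclosed $1$-forms of $S^3$. The eigenvalues are the integers $\nu$ with $|\nu|\geq2$, and we get $e(r)=\sum_\nu c_\nu r^{2\nu}$ with $c_\nu\geq0$. By Cauchy--Schwarz,
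\[
1=e(1/2)^2\leq e(1)\,e(1/4)\leq1 .
\]
Equality forces a single $\nu$ to occur, with $4^{-\nu}=32$. This is impossible.
\end{proof}

\begin{prop}\label{instlimit}
There are $\varepsilon_l\to0$ and $\delta_l>0$ such that $F_{A_{\varepsilon_l}}/\delta_l$ converges smoothly on compact subsets of $T\setminus\{p_1,\dots,p_q\}$. In a parallel frame over $\R^4$, one component of the limit is a periodic solution with $E=c=0$ which has a pole.
\end{prop}
\begin{proof}
Fix $j$, write $\rho=\rho_{j,\varepsilon}$, and define $e(r)$ with centre $x_{j,\varepsilon}$. The $q$ bubbles carry all the energy. So we can fix $r_0$ small and $R$ large such that, for small $\varepsilon$, the energy between the radii $R\rho/4$ and $r_0$ is less than $\eta$.

The standard instanton has $|F|^2$ proportional to $(1+|x|^2)^{-4}$, so its ratio $e(r/2)/e(r)$ tends to $16$ as $r\to\infty$. Increasing $R$, we get for small $\varepsilon$
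\begin{equation}\label{doubling}
e(r/2)\leq32\,e(r)
\end{equation}
whenever $R\rho\leq r\leq2R\rho$. Then \eqref{doubling} holds for all $r\in[R\rho,r_0]$. Indeed, by Lemma \ref{annuli}, a failure at $r$ would propagate to $r/2,r/4,\dots$, and would reach the interval $[R\rho,2R\rho]$.

Let $\delta_\varepsilon^2$ be the energy of $A_\varepsilon$ outside the balls of radius $r_0/2$ around the centres. It is positive, since ASD connections are analytic in Coulomb gauge and $A_\varepsilon$ is not flat. By \eqref{doubling}, the forms $F_{A_\varepsilon}/\delta_\varepsilon$ are locally bounded in $L^2$ away from the $p_j$. A subsequence converges there smoothly to a closed ASD form $\Omega$ with values in $V_0$. It is nonzero by our normalisation. Its energy on the dyadic annulus of radius $r$ around $p_j$ is $O(r^{-5})$.

Let $u$ be a nonzero component of the lift of $\Omega$ to $\R^4$. It is harmonic away from the lifts of the $p_j$, and transforms by one of the characters $a,b,ab$. By the mean value property it is $O(r^{-9/2})$ near these points. So it extends to a distribution which satisfies \eqref{main} with $E=c=0$. If it had no pole, it would agree off $\Sigma$ with a bounded harmonic function, that is, with a constant. The character is nontrivial, so this constant would be zero.
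\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
\begin{proof}[Proof of Theorem \ref{thm2}]
Say that the component given by Proposition \ref{instlimit} is $u=\langle\Omega_{ij},f_1\rangle$, where $(f_1,f_2,f_3)$ is a parallel frame. Fix $k$, and let $P$ be the bundle of oriented orthonormal frames $(f_1,f_2,f_3)$ of $V_q$. Define $\Psi_A:P\to\R^N$ by
\[
\Psi_A=\big(\langle\nabla_1^{\alpha_1}\cdots\nabla_4^{\alpha_4}F_{ij},f_1\rangle\big)_{|\alpha|\leq k,\ \alpha_4\leq1}.
\]
Its image is gauge invariant. By Proposition \ref{instlimit}, each point $(\p^\alpha u(x))_\alpha$ is a limit of points of $\delta_l^{-1}\Psi_{A_{\varepsilon_l}}(P)$. These points are Zariski dense by Theorem \ref{thm1}. By Lemma \ref{family}, for very general $A\in\mathcal{M}_q$ the set $\Psi_A(P)$ is Zariski dense for all $k$.

Coulomb gauges make $P$ a connected real analytic manifold on which $\Psi_A$ is analytic. So the components of $\Psi_A$ remain algebraically independent over any nonempty open set $U\subset T$. Suppose that in some gauge over $U$ the coefficients of $A$ lie in $\cF_2$. The components of $\Psi_A$ are polynomials in the derivatives of these coefficients of order at most $k+1$, and in the three entries of $f_1$. Hence $N=O(k^2)$. But $N\geq\binom{k+3}{3}$, a contradiction.
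\end{proof}

\section{Ricci-flat metrics of Kummer type}\label{S6}

\subsection{The first order term}
For small $\varepsilon>0$ the class $\pi^*[\omega_0]-\varepsilon[\mathcal{E}]$ is K\"ahler. Let $\omega_\varepsilon$ be its Ricci-flat metric \cite{Ya}, which we also regard as a metric on $T\setminus S$. There we have
\begin{equation}\label{MA}
\omega_\varepsilon=\omega_0+dd^c\varphi_\varepsilon,\qquad \omega_\varepsilon^n=(1-c_0\varepsilon^n)\,\omega_0^n .
\end{equation}
Here $\varphi_\varepsilon$ is the potential of the positive current $\omega_\varepsilon+\varepsilon[\mathcal{E}]$. It extends to an $\omega_0$-plurisubharmonic function on $T$, and we normalise it to have mean zero. The second equation holds because $\pi$ is crepant. The constant $c_0$ is a positive multiple of $\mathcal{E}\cdot(-\mathcal{E})^{n-1}>0$.

We use a theorem of Collins and Tosatti \cite[Theorem 1.6]{CT}. If a path of K\"ahler classes on a Calabi--Yau manifold converges to a nef and big class, then the Ricci-flat metrics converge smoothly on compact sets outside the null locus of that class. For $\pi^*[\omega_0]$, the null locus is the exceptional set of $\pi$.

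In this section $\Delta=\mathrm{tr}_{\omega_0}dd^c$, a positive multiple of the Euclidean Laplacian.

\begin{prop}\label{CYlimit}
Let $\delta_\varepsilon=n\big(1-(1-c_0\varepsilon^n)^{1/n}\big)$. Along a sequence $\varepsilon\to0$, the functions $u_\varepsilon=\varphi_\varepsilon/\delta_\varepsilon$ converge smoothly on compact subsets of $T\setminus S$ to a function $u$ with
\[
\Delta u=-1+\sum_{p\in S}m_p\delta_p,\qquad m_p\geq0,\qquad\sum_{p\in S}m_p=\Vol(T).
\]
\end{prop}
\begin{proof}
By \eqref{MA} and the inequality of arithmetic and geometric means, $\Delta\varphi_\varepsilon\geq-\delta_\varepsilon$ on $T\setminus S$. This inequality holds on $T$ in the sense of measures, because $\Delta\varphi_\varepsilon+n$ is a positive measure. Thus $\Delta u_\varepsilon+1$ is a positive measure of mass $\Vol(T)$. By Green's formula, a subsequence of $u_\varepsilon$ converges in $L^1$ to some $u$, and $\Delta u+1$ is a positive measure of the same mass.

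In particular $\varphi_\varepsilon\to0$ in $L^1$. So the smooth limit of $\omega_\varepsilon$ on $T\setminus S$ is $\omega_0$. Now \eqref{MA} can be written $L_\varepsilon u_\varepsilon=-c_0\varepsilon^n/\delta_\varepsilon$, where
\[
L_\varepsilon\psi=n\int_0^1\frac{(\omega_0+s\,dd^c\varphi_\varepsilon)^{n-1}\wedge dd^c\psi}{\omega_0^n}\,ds .
\]
The right side tends to $-1$, and the coefficients of $L_\varepsilon$ tend smoothly to those of $\Delta$ on compact subsets of $T\setminus S$. Interior elliptic estimates and the $L^1$ bound give smooth convergence of $u_\varepsilon$ there, and $\Delta u=-1$ on $T\setminus S$. Hence the measure $\Delta u+1$ is supported in $S$.
\end{proof}

\subsection{Proof of Theorem \ref{thm3}}
Let $g$ be a Ricci-flat K\"ahler metric and let $p,q\geq2$. We symmetrise the tensor $\nabla^{p-2}\bar\nabla^{q-2}\Rm$ in its $p$ holomorphic indices and in its $q$ antiholomorphic indices, and denote by $\Psi_{p,q}$ the trace-free part of the result. Together, the $\Psi_{p,q}$ with $p+q\leq k$ define a map
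\[
\Psi_g:P\to W_k
\]
on the unitary frame bundle. Here $W_k$ is the space of real harmonic polynomials on $\C^n$ of degree at most $k$, all of whose terms have bidegree $(p,q)$ with $p,q\geq2$. The polynomials with $p\leq1$ or $q\leq1$ account for only $O(k^n)$ dimensions. As $n\geq2$, it follows that $\dim W_k$ grows like $k^{2n-1}$.

\begin{lem}\label{universal}
In a unitary frame, the components of $\nabla^j\Rm$ with $j\leq k-4$ are universal polynomials in the components of $\Psi_g$.
\end{lem}
\begin{proof}
We argue by induction on $j$, modulo universal polynomials in the $\nabla^i\Rm$ with $i<j$. Modulo these, covariant derivatives commute. By the K\"ahler symmetries and the second Bianchi identity, a component of $\nabla^jR_{a\bar bc\bar d}$ is then symmetric in all its holomorphic indices and in all its antiholomorphic indices. Any trace can therefore be moved onto $\Rm$, where it vanishes. So the component equals the corresponding component of some $\Psi_{p,q}$ with $p+q=j+4$.
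\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
We apply Lemma \ref{family} to the K\"ahler cone of $X$. The Monge--Amp\`ere equation is polynomial in the class, the potential and the normalising constant. Its linearisation in the last two variables is invertible, when potentials have mean zero. So the Ricci-flat metric depends analytically on the class, in each H\"older norm. The Gram--Schmidt process identifies the unitary frame bundles analytically as well.

Let $u$ be given by Proposition \ref{CYlimit}. On compact subsets of $T\setminus S$ we have $\omega_\varepsilon=\omega_0+\delta_\varepsilon(dd^cu+o(1))$ with all derivatives. Hence $\Psi_{p,q}/\delta_\varepsilon$ converges to a fixed nonzero multiple of the tensor $\p^p\bar\p^qu$, which is trace-free since $\Delta u$ is constant. The lift of $u$ to $\R^{2n}$ is a periodic solution with a pole. By Theorem \ref{thm1}, its Taylor coefficients of orders $3$ to $k$ range over a Zariski dense set of harmonic polynomials. The projection of this set to $W_k$ is Zariski dense too.

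Therefore, for a very general class, $\Psi_g(P)$ is Zariski dense in $W_k$ for all $k$. The metric is real analytic and $P$ is connected, so the same holds over every nonempty open subset of $X$.

By Lemma \ref{universal}, a relation as in (i) can be rewritten as a polynomial on $W_k$ which vanishes on this dense set. That polynomial is zero, which proves (i).

Suppose that the coefficients of $g$ lie in $\cF_{2n-2}$ in some coordinates. The components of $\Psi_g$ are rational functions of their derivatives of order at most $k-2$, and of the $4n^2$ real entries of the frame. Hence $\dim W_k=O(k^{2n-2})$, which is false. This proves (ii).
\end{proof}

\section{Further consequences and remarks}\label{S7}

\subsection{Other operators}
The class $\cF_{m-2}$ is stable under differentiation. So Corollary \ref{cor1} extends to every kernel from which a periodic solution with a pole is obtained by a differential operator with constant coefficients. This applies to the Green function of each power $\Delta^j$ on a flat torus of dimension $m\geq3$. It also applies to the velocity of the periodic Stokes flow due to a point force, since its Laplacian gives the pressure gradient, up to a constant.

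\subsection{Role of the assumptions}
For $m=2$ and $E=0$ we have $\mu_\kappa=|\kappa|$. There is then only one class, and Lemma \ref{thin} fails, in agreement with the differential equation of $\wp$.

Theorem \ref{thm1} also fails when there are too few periods. If the periods span at most $m-2$ dimensions, the Green function is invariant under rotations of the remaining variables, and this is an extra equation of first order. It may even be elementary, as on $S^1\times\R^3$, where
\[
\sum_{j\in\Z}\frac1{(x-j)^2+r^2}=\frac{\pi}{r}\,\frac{\sinh2\pi r}{\cosh2\pi r-\cos2\pi x}.
\]

\subsection{Special solutions}
Theorems \ref{thm2} and \ref{thm3} exclude a finite formula for any set of instantons, or of K\"ahler classes, of positive measure. Our method says nothing about a single prescribed solution, such as the Ricci-flat metric in the hyperplane class of the Fermat quartic. We expect that this metric is not differentially algebraic either.

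\end{document}
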